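\documentclass[11pt,oneside]{amsart}
\usepackage{geometry,amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ex}{\operatorname{ex}}

\begin{document}
\title[Hamiltonian Detachments]{Hamiltonian Detachments of Complete Uniform Hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A {\it Hamilton $\ell$-cycle} in a $k$-uniform hypergraph is a spanning cyclic sequence of edges, each an interval in a cyclic order of the vertices, in which consecutive edges share $\ell$ vertices. It is {\it loose} if $\ell=1$. In 2014, K\"uhn and Osthus conjectured that for large $n$ the complete hypergraph $K_n^k$ decomposes into Hamilton $\ell$-cycles whenever the obvious divisibility conditions hold. We prove this for all $k$ and $\ell$ such that $k-\ell$ does not divide $k$. In particular, we settle the conjecture for loose cycles, for which $n\geq k^C$ suffices with an absolute constant $C$. The proof amalgamates pairs of consecutive vertices in many cycles, and then detaches them again so as to move one edge at a time.
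\end{abstract}
\maketitle

\section{Introduction and Statement of Main Result}

A {\it $k$-graph} is a hypergraph whose edges have size $k$, and $K_n^k$ is the complete $k$-graph on $n$ vertices. Let $1\leq\ell<k$, and suppose that $k-\ell$ divides $n$. A {\it Hamilton $\ell$-cycle} of $K_n^k$ is formed as follows.
\begin{enumerate}[label=(\roman*)]
\item Place the vertices in the positions $1,\dots,n$ around a circle.
\item Take as edges the $n/(k-\ell)$ intervals of length $k$ whose first position is congruent to $1$ modulo $k-\ell$.
\end{enumerate}
The cycle is {\it loose} if $\ell=1$, and {\it tight} if $\ell=k-1$. Walecki decomposed $K_n^2$ into Hamilton cycles for odd $n$, and Baranyai \cite{Bar} decomposed $K_n^k$ into perfect matchings, which correspond to $\ell=0$. K\"uhn and Osthus \cite{KO} (see also \cite[Conjecture 5.8]{KOicm}) conjectured that for $n\geq n_0(k)$, $K_n^k$ decomposes into Hamilton $\ell$-cycles provided that $k-\ell$ divides $n$ and $n/(k-\ell)$ divides $\binom nk$. For tight cycles this had been conjectured by Bailey and Stevens \cite{BS}.

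Earlier work approaches the conjecture from two sides. On one side, the decomposition is exact but the notion of a cycle is relaxed. K\"uhn and Osthus \cite{KO} obtained decompositions into Hamilton Berge cycles. Bahmanian \cite{Bah}, building on Hilton \cite{Hil} and Nash-Williams \cite{NW}, showed how to split an amalgamated vertex so that every color class is shared fairly and stays connected. For example, his theorem decomposes $K_n^k$ into connected almost regular spanning sub-hypergraphs with $n/(k-1)$ edges each, subject to divisibility. These have the degree sequence of a loose cycle, but an edge may meet three or more others. Exact decompositions are also known for resolvable designs \cite{Kee} and for perfect matchings in dense hypergraphs \cite{CGL}, where the factors have bounded components.

On the other side, the cycles are genuine but some edges are left over. Frieze and Krivelevich \cite{FK} and Bal and Frieze \cite{BF} covered almost all edges of pseudorandom $k$-graphs by edge-disjoint Hamilton $\ell$-cycles. The most general approximate results of which we are aware are due to Ehard and Joos \cite{EJ} and to Joos, K\"uhn and Sch\"ulke \cite{JKS}.

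We use detachments to remove the error term, and obtain the following.

\begin{theorem}\label{main}
For every positive integer $a$ there is a constant $C$ with the following property. Let $1\leq \ell<k$ satisfy
$$a<\frac{k}{k-\ell}<a+1,$$
let $n\geq k^C$ be a multiple of $k-\ell$, and let $m=n/(k-\ell)$. Then the edges of $K_n^k$ can be partitioned into
\begin{enumerate}
\item[\textup{(H1)}] $\lfloor\binom nk/m\rfloor$ Hamilton $\ell$-cycles, and
\item[\textup{(H2)}] a set of fewer than $m$ consecutive edges of one more Hamilton $\ell$-cycle.
\end{enumerate}
\end{theorem}

Thus the K\"uhn--Osthus conjecture holds whenever $k-\ell$ does not divide $k$. To our knowledge it was not previously known for any such pair $(k,\ell)$, including loose cycles in $3$-graphs. The uniformity may also grow with $n$. For loose cycles with $k\geq3$, and more generally for all $\ell<k/2$, we have $a=1$, so the theorem applies to all $k\leq n^{1/C}$ with $C$ absolute. We do not treat the case in which $k-\ell$ divides $k$, which includes tight cycles.

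Our local move resembles the basic step of \cite{Bah}: split an amalgamated vertex in two, sharing its hinges fairly without breaking any color class. We split a vertex obtained by amalgamating two consecutive vertices of a cycle. If $k-\ell$ does not divide $k$, this vertex can have odd degree. One hinge may then go to either subvertex, and both choices give a Hamilton $\ell$-cycle. We connect many such hinges into a network. By choosing all the detachments together, we exchange an arbitrary subset of a reserved set of edges for the edges of cycles prepared in advance.

Several other ingredients have precedents. Preparing to absorb any leftover inside a random reserve follows Delcourt and Postle \cite{DP}. Sorting networks were used to build flexible structures in \cite{KLOP,MP}, and rebalancing the edges at two vertices appears in \cite{BM}. The reduction to digraphs on random blocks comes from \cite{FK,BF}, and correcting weights before applying a matching theorem is the boosting idea of \cite{GKLO}.

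Section \ref{notation} fixes notation and lists the results that we quote. Section \ref{hinges} describes the detachment step, and Section \ref{frames} completes partial cycles. The network is built in Section \ref{network}, and most edges are covered in Section \ref{blocks}. In Section \ref{lambda} we apply Theorem \ref{main} to complete multi-hypergraphs. The theorem itself is proved in Section \ref{proof}.

\section{Notation and Quoted Results}\label{notation}

Let $V$ be the vertex set. We identify a $k$-graph with its edge set. Its {\it codegree} is the largest number of edges containing a $(k-1)$-set. We write $S+v$ for $S\cup\{v\}$, and $x\approx y$ for $\lfloor y\rfloor\leq x\leq\lceil y\rceil$. Put
$$d=k-\ell,\qquad k=ad+r,\qquad b=ad,\qquad Q=\frac1n\binom nk .$$
Then $1\leq r<d$ and $\ell<b<k$, and every vertex of $K_n^k$ has degree $kQ$. Let
$$\gamma=n^{-1/(2000(a+1)^2)},\quad \xi_0=\gamma^{1/(50a)},\quad \xi_1=\xi_0^{1/(50a)},\quad \xi_2=\xi_1^{1/(50a)},\quad \Lambda=\lceil k\log^2n\rceil .$$
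We choose $C$ so that $n\geq k^C$ forces $n$ to be large in terms of $a$, and
$$\Lambda^{10}\leq 1/\xi_2 .$$
All implied constants depend only on $a$.

An event is {\it very likely} if it fails with probability $e^{-\Omega(\Lambda)}$. The intersection of $n^{O(k)}$ such events is again very likely. We use the following standard bounds \cite{McD}.
\begin{enumerate}
\item[(P1)] Let $Z$ be a sum of $[0,1]$-valued variables that are revealed in turn. If their conditional expectations always sum to at most $\mu$, then very likely $Z\leq\mu+\sqrt{\Lambda\mu}+\Lambda$. If they always sum to at least $\mu$, then very likely $Z\geq\mu-\sqrt{\Lambda\mu}-\Lambda$.
\item[(P2)] A martingale with $t$ bounded steps very likely moves by at most $\sqrt{\Lambda t}$. A function of a random permutation of $t$ objects that changes by $O(1)$ under a transposition is very likely within $\sqrt{\Lambda t}$ of its mean.
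\end{enumerate}

A family of sets is {\it laminar} if any two of its members are disjoint or nested. The first lemma follows by applying \cite[Lemma 2]{NW} repeatedly.

\begin{lemma}[Nash-Williams]\label{nw}
Let $\mathcal A,\mathcal B$ be laminar families of subsets of a finite set, and let $\lambda$ be a positive integer. The set can be partitioned into $Z_1,\dots,Z_\lambda$ so that $|Z_i\cap P|\approx|P|/\lambda$ for all $i$ and all $P\in\mathcal A\cup\mathcal B$.
\end{lemma}

Next is the Lov\'asz local lemma in the form of \cite[Theorem 1.1]{HSS}, with each bad event given the weight twice its probability.

\begin{lemma}\label{lll}
Consider finitely many independent random variables and finitely many bad events, each determined by at most six variables. Suppose that for each variable, the probabilities of the bad events involving it sum to at most $1/24$. Then with positive probability no bad event occurs. Conditioning on this multiplies the probability of an event determined by $t$ variables by at most $2^t$.
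\end{lemma}

The last result is the case $\delta=1/2$ of \cite[Theorem 1.2]{EGJ}.

\begin{theorem}[Ehard, Glock and Joos]\label{egj}
Let $q\geq2$, let $\varepsilon=1/(100q^2)$, and let $\Delta$ be large in terms of $q$. Let $\mathcal H$ be a $q$-graph with at most $\exp(\Delta^{\varepsilon^2})$ edges, in which each vertex lies in at most $\Delta$ edges and each pair in at most $\Delta^{1/2}$ edges. Suppose that we are given at most $\exp(\Delta^{\varepsilon^2})$ functions $f:\mathcal H\to[0,\infty)$, each with total weight $f(\mathcal H)\geq\Delta^{3/2}\max f$. Then $\mathcal H$ has a matching $\mathcal M$ such that $f(\mathcal M)=(1\pm\Delta^{-\varepsilon})f(\mathcal H)/\Delta$ for each of them.
\end{theorem}

\section{Odd Hinges}\label{hinges}

As in \cite{Bah}, a {\it hinge} is an occurrence of a vertex in an edge. To {\it amalgamate} two vertices is to identify them, and to {\it detach} them is to share the hinges between them again.

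An edge of a Hamilton $\ell$-cycle contains exactly one of the positions $i,i+1$ if and only if it starts at $i+1$ or ends at $i$. There is an edge of the first kind when $i\equiv0$, and one of the second kind when $i\equiv r\pmod d$. As $r\not\equiv0$, these cases are exclusive. In either case, amalgamating the vertices at $i$ and $i+1$ gives a vertex $\alpha$ that occurs twice in each of $a$ edges and once in one further edge. We call this last occurrence the {\it odd hinge} at $i$.

\begin{lemma}\label{switch}
In a Hamilton $\ell$-cycle, choose disjoint pairs of positions $\{i,i+1\}$ with $i\equiv0$ or $r\pmod d$, whose odd hinges lie in distinct edges. Amalgamate each pair, and detach it so that no edge repeats a vertex and the odd hinge goes to the other subvertex. The result is a Hamilton $\ell$-cycle, and only the edges carrying these odd hinges have changed.
\end{lemma}
\begin{proof}
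The result is the cycle obtained by transposing each chosen pair in the cyclic order. A transposition does not affect an edge that contains both or neither of its positions.
\end{proof}

The detachments will be coordinated by the butterfly network, whose packing property is well known \cite{Lei}. Its nodes are the pairs $(i,h)$ with $0\leq i<2^t$ and $0\leq h\leq t$. There is an arc from $(i,h)$ to $(i',h+1)$ if $i$ and $i'$ agree in all binary digits except possibly that of $2^h$.

\begin{lemma}\label{butterfly}
Any $j$ nodes of the form $(i,0)$ can be joined by disjoint directed paths to $(0,t),\dots,(j-1,t)$.
\end{lemma}
\begin{proof}
Let the first coordinates be $i_0<\dots<i_{j-1}$. Join $(i_p,0)$ to $(p,t)$ by correcting the digits in order. If the paths for $p<p'$ meet at level $h$, then $2^h$ divides $p'-p$, while $p'-p\leq i_{p'}-i_p<2^h$. This is impossible.
\end{proof}

\section{Frames and Reservoirs}\label{frames}

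A {\it piece} is a sequence of distinct vertices whose length is a multiple of $d$ and is at least $b$. Its {\it edges} are the sets of $k$ consecutive entries that start at a position congruent to $1$ modulo $d$. Its $2b$ {\it end sets} are its initial and final segments of lengths $1,\dots,b$. A {\it block} is a piece of length $b$, so it has no edges.

If $P,P'$ are disjoint pieces, then $PP'$ has exactly $a$ edges besides those of $P$ and $P'$, namely those that start among the last $b$ entries of $P$. These form the {\it link} from $P$ to $P'$. Each is the union of an end set of $P$ and an end set of $P'$. Pieces that partition $V$, placed in any cyclic order, give a Hamilton $\ell$-cycle consisting of their edges and the links between consecutive pieces.

An entry of a piece has {\it excess} $1-r/d$ if its position is congruent to one of $1,\dots,r$ modulo $d$, and excess $-r/d$ otherwise. The excesses in a piece sum to zero. In a cycle made of pieces, the degree of a vertex is $k/d$ plus its excess.

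A {\it frame} is a set, possibly empty, of disjoint pieces. We write $U$ for the set of vertices that it does not cover. A {\it completion} of the frame is a Hamilton $\ell$-cycle made of its pieces and further pieces on $U$. For $T\subseteq V\setminus U$, let $p(T,e)$ be the probability that $T$ together with a uniformly random $(k-|T|)$-subset of $U$ is the $k$-set $e$. The {\it load} of the frame at $e$ is
$$|U|\,p(\varnothing,e)+\sum_Tp(T,e),$$
where $T$ runs over the end sets of its pieces.

Let $\xi\in\{\xi_0,\xi_1,\xi_2\}$ and $s=\lceil\xi^{-2a}\rceil$. A $k$-graph $X$ is a {\it $\xi$-reservoir} if the following hold.
\begin{enumerate}
\item[(R1)] Every $(k-1)$-set lies in $(1\pm n^{-1/3})\xi n$ edges of $X$.
\item[(R2)] For any disjoint blocks $B_1,\dots,B_s,B_1',\dots,B_s'$, at least $\xi^as^2/2$ of the links from some $B_i$ to some $B'_j$ are contained in $X$.
\end{enumerate}
A random $k$-graph of density $\xi$ is very likely a reservoir. Indeed, (R1) follows from (P1). The links in (R2) are edge-disjoint, so (R2) fails with probability at most $n^{2sb}\exp(-\xi^as^2/8)$. Assigning each $k$-set independently to at most one of three classes, we may therefore fix, for the rest of the paper, pairwise disjoint $k$-graphs $X_0,X_1,X_2$ such that $X_i$ is a $\xi_i$-reservoir.

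To complete frames we need a Hamiltonicity criterion. Its proof uses the familiar double rotations for digraphs \cite{Fri}.

\begin{lemma}\label{ham}
Suppose that a digraph has all in-degrees and out-degrees at least $10q$, and has an arc from $S$ to $T$ for any disjoint $q$-sets $S,T$ of vertices. Then it has a directed Hamilton cycle.
\end{lemma}
\begin{proof}
A nonempty set has at least $10q$ out-neighbors. A set of more than $10q$ vertices has all but fewer than $q$ vertices as out-neighbors, and a set that omits fewer than $10q$ vertices has all vertices as out-neighbors. By Hall's theorem the vertices can be partitioned into directed cycles. Take as few cycles as possible, and suppose that there are at least two.

The hypotheses imply strong connectivity, so two cycles can be joined into a path. Extend this path by whole cycles at both ends for as long as possible. We obtain a path $v_1\dots v_t$ containing all out-neighbors of $v_t$ and all in-neighbors of $v_1$. Let $I$ and $J$, respectively, be their sets of indices. It suffices to find a cycle with vertex set $\{v_1,\dots,v_t\}$, so we may assume that $v_tv_1$ is not an arc. Let $x$ be the $q$th smallest element of $I$.

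If $J$ has $q$ elements that are at least $x$, then there is an arc $v_{i-1}v_{j+1}$ with $i\in I$, $j\in J$ and $i\leq x\leq j$. The required cycle is $v_1\dots v_{i-1}v_{j+1}\dots v_tv_i\dots v_jv_1$.

Otherwise $J$ has $9q$ elements below $x$, and $I$ has $9q$ elements above $x$. Let $I_1$ consist of the first $q$ elements of $I$ above $x$, and $I_2$ of the next $2q$. For at least $q$ indices $h\in I_2$ there is an arc $v_{i-1}v_h$ with $i\in I_1$. Each gives a path
$$v_x\dots v_{i-1}v_h\dots v_tv_i\dots v_{h-1}.$$
So the spanning paths of $\{v_x,\dots,v_t\}$ that start at $v_x$ have at least $q$ different last vertices. Symmetrically, the spanning paths of $\{v_1,\dots,v_x\}$ that end at $v_x$ have at least $q$ different first vertices. An arc from one of the former to one of the latter gives the cycle.
\end{proof}

\begin{lemma}\label{link}
Let $X$ be a $\xi$-reservoir, and consider a list of frames with the following properties.
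\begin{enumerate}
\item[\textup{(L1)}] Each frame has $|U|\geq n^{1/2}$ and has at most $\xi^{5a}|U|$ pieces. For every $(k-1)$-set $S$, at least $\xi|U|/2$ vertices $v\in U$ satisfy $S+v\in X$.
\item[\textup{(L2)}] The total load at every $k$-set is at most $\xi^{20a}$.
\end{enumerate}
Then the frames have completions whose new edges are all distinct and lie in $X$. If $|U|\geq n/2$ for every frame, we may also require that for each vertex $v$, its excesses in the completions of the frames with $v\in U$ sum to $O(n^{-1/2}Q)$.
\end{lemma}
\begin{proof}
Summing (L2) over all $k$-sets shows that the sizes $|U|$ sum to at most $\xi^{20a}\binom nk$. In particular there are at most $n^k$ frames. Put $D=\lceil\xi^{-4a}\rceil$ and $\rho=(\xi/4)^a$. We treat the frames in turn, and let $F$ be the set of edges of $X$ used so far. We stop if a completion is not found, or if the following condition fails:
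\begin{equation}\label{inv}
|\{v\in U:S+v\in F\}|\leq\xi^{10a}|U|\quad\text{for every frame and every $(k-1)$-set $S$.}
\end{equation}

Consider the current frame and a uniformly random ordering of $U$. Suppose that $O(kD)$ entries have been exposed, and that $S$ is a known $(k-1)$-set. By (L1) and \eqref{inv}, a further entry $v$ satisfies
\begin{equation}\label{step}
\Pr(S+v\in X\setminus F)\geq\xi/4,\qquad \Pr(S+v\in F)\leq2\xi^{10a}.
\end{equation}
Choose $0\leq j<a$ with $|U|\equiv jd\pmod b$. The first $b+jd$ entries form a piece, which we call the {\it stub}. Cut the remaining entries into $q$ blocks. By \eqref{step}, the $j$ edges of the stub lie in $X\setminus F$ with probability at least $\rho$. We sample the ordering conditionally on this event.

Let $t=\lfloor q/(D+1)\rfloor$. By (L1) we can list the pieces of the frame, the stub and some of the blocks as $P_1,\dots,P_t$. Divide the other blocks into sets $\mathcal B_1,\dots,\mathcal B_t$, each of size between $D$ and $2D$. These choices refer only to positions in the ordering and are made in advance. Define a digraph $\Gamma_i$ on $\mathcal B_i\cup\{*\}$ in which an ordered pair is an arc if its link is contained in $X\setminus F$. Here $*$ stands for $P_i$ as a tail and for $P_{i+1}$ as a head, with $P_{t+1}=P_1$. Hamilton cycles in all the $\Gamma_i$ give a completion.

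Fix a vertex of $\Gamma_i$. In the unconditioned ordering, expose the corresponding piece, and then the other blocks of $\mathcal B_i$ entry by entry. Read each block forwards when considering outgoing links, and backwards for incoming links. The $a$ edges of a link are completed at different entries. By \eqref{step} and (P1), very likely every in-degree and out-degree is at least $\rho D/2\geq10(s+1)$, and at most $3\Lambda$ of the links leaving any vertex of $\Gamma_i$ meet $F$. This remains very likely after the conditioning. By (R2), there are then at least $\xi^as^2/2-3\Lambda s>0$ arcs from any $s$ blocks of $\mathcal B_i$ to any other $s$. Lemma \ref{ham}, with parameter $s+1$, gives the completion.

We next check \eqref{inv}. In the unconditioned ordering, the probability that $e$ is an edge of the stub or of one of the links considered is $O(D)$ times the load of the frame at $e$. Hence the conditional probabilities that $e$ is used, summed over all frames, are $O(D\xi^{20a}/\rho)=O(\xi^{15a})$. Since $d\geq2$, a cycle has at most one edge containing a given $(k-1)$-set. So by (P1), very likely \eqref{inv} never fails.

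Finally, suppose that always $|U|\geq n/2$. Then there are at most $Q$ frames. Given the stub, every other vertex of $U$ has expected excess zero, and a given vertex lies in the stub with probability $O(k/(\rho n))$. The last assertion follows from (P2).
\end{proof}

For $|T|\leq k$, let $\wt(T,e)=1/\binom{n-|T|}{k-|T|}$ if $T\subseteq e$, and $\wt(T,e)=0$ otherwise. A family of pieces is {\it $\varepsilon$-sparse} if
\begin{enumerate}[label=(\roman*)]
\item each piece has length at most $3k$,
\item each vertex lies in at most $\varepsilon Q$ pieces, and
\item $\sum_T\wt(T,e)\leq\varepsilon$ for each $k$-set $e$, where $T$ runs over all end sets of the pieces.
\end{enumerate}
One piece contributes at most $4k/n$ to the sum in (iii).

\begin{lemma}\label{group}
A $\xi^{30a}$-sparse family can be partitioned into frames that have $|U|\geq n/2$, satisfy \textup{(L1)} for any $\xi$-reservoir, and have total load at most $\xi^{21a}$ at every $k$-set.
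\end{lemma}
\begin{proof}
Let $\varepsilon=\xi^{30a}$. There are at most $\varepsilon Qn$ pieces, and each meets at most $3k\varepsilon Q$ others. Color them greedily so that pieces of the same color are disjoint, and cut the color classes into frames with at most $\xi^{5a}n/2$ pieces. This gives $O(\varepsilon\xi^{-5a}Q)$ frames. Each covers at most $\xi n/4$ vertices. So (L1) follows from (R1), and $p(T,e)\leq2\wt(T,e)$. The total load is therefore $O(\varepsilon\xi^{-5a})$.
\end{proof}

In the next lemma, a list with a repeated vertex is given weight zero.

\begin{lemma}\label{weight}
Let $0\leq j\leq k-1$ and $j\leq t\leq k$, and let $e$ be a $k$-set.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $T$ consists of a fixed $j$-set $S$ and $t-j$ independent uniform vertices, then $\E\wt(T,e)\leq\wt(S,e)$.
\item Let $R$ be a $k$-graph with codegree at most $\varepsilon n$. For $x\in R$, let $T_x$ consist of a uniformly random $j$-subset of $x$ and $t-j$ independent uniform vertices. Then $\sum_{x\in R}\E\wt(T_x,e)\leq2\varepsilon$.
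\end{enumerate}
The bounds at most double if the added vertices are conditioned to be distinct and to avoid a given set of at most $k$ vertices.
\end{lemma}
\begin{proof}
For $S\subseteq e$, the expectation in (i) is
$$\frac{(k-j)!}{(k-t)!\,n^{t-j}}\binom{n-t}{k-t}^{-1}\leq\binom{n-j}{k-j}^{-1}.$$
Each of the $\binom kj$ subsets $S$ of $e$ of size $j$ lies in at most $2\varepsilon\binom{n-j}{k-j}$ edges of $R$, and each such edge selects $S$ with probability $1/\binom kj$. This gives (ii). The conditioning event has probability at least $1/2$.
\end{proof}

\section{A Network of Hinges}\label{network}

\begin{lemma}\label{absorb}
There is a $k$-graph $A$, disjoint from $X_0$, such that the following hold.
\begin{enumerate}
\item[\textup{(A1)}] The codegree of $A$ is at most $2\xi_2n$.
\item[\textup{(A2)}] Any two vertex degrees in $A$ differ by $O(n^{-1/2}Q)$.
\item[\textup{(A3)}] For every $X'\subseteq X_0$, the $k$-graph $A\cup X'$ can be partitioned into Hamilton $\ell$-cycles and a set of fewer than $m$ consecutive edges of one more Hamilton $\ell$-cycle.
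\end{enumerate}
\end{lemma}
\begin{proof}
Apply Lemma \ref{link} to $X_1$ and $\lceil|X_0|/m\rceil$ empty frames, whose total load is $O(k\xi_0)$. List the edges of the resulting cycles as $o_1,o_2,\dots$, cycle by cycle and in order along each cycle.

Take the smallest butterfly with $2^t\geq|X_0|$. Add a node for each edge of $X_0$, with an arc to its own node at level $0$. For $1\leq i\leq|X_0|$, add a node for $o_i$, with an arc from $(i-1,t)$. We call the added nodes {\it roots}, and identify them with their edges. The roots form a $k$-graph of codegree at most $2\xi_1n$. The network has $O(\Lambda|X_0|)$ nodes, its in-degrees and out-degrees are at most two, and no arc joins two roots.

\medskip\noindent{\it Step 1: formal pieces.}
Give each node $z$ its own symbols $z_1,\dots,z_k$, and give each arc its own $k$ symbols. For an arc from $x$ to $z$ with symbols $y_1,\dots,y_k$, let
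$$(\sigma_1,\dots,\sigma_{3k})=(x_1,\dots,x_k,y_1,\dots,y_k,z_1,\dots,z_k).$$
If $z$ has two incoming arcs, then for the second one we list the symbols of $z$ in reverse order. Subdivide the arc by the nodes $\{\sigma_{i+1},\dots,\sigma_{i+k}\}$ for $1\leq i\leq2k-1$. The values $i=0$ and $i=2k$ correspond to $x$ and $z$.

For each node $\{\sigma_{i+1},\dots,\sigma_{i+k}\}$ of the subdivided network that has an incoming arc, form one sequence of $(a+2)d$ symbols, using the first incoming arc if there are two. Put
$$\sigma_{i+1},\dots,\sigma_{i+k},\sigma_i$$
in the positions $d+1,\dots,d+k+1$. If the node has a second incoming arc, with symbols $y'_1,\dots,y'_k$, put $y_k'$ in position $d$. Fill all other positions with new symbols that are used nowhere else.

This formal piece has two edges. The one starting at position $d+1$ is its node. The one starting at position $1$ contains a new symbol, since $d\geq2$. Thus all formal edges are distinct. The piece was chosen to have the following property:
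\begin{equation}\label{move}
\parbox{0.8\textwidth}{moving the odd hinge at $d+k$ turns the node into its first in-neighbor, and moving the odd hinge at $d$ turns it into its second in-neighbor, if there is one.}
\end{equation}

\medskip\noindent{\it Step 2: choosing the vertices.}
Assign to the symbols $z_1,\dots,z_k$ of a root a uniformly random ordering of its edge. All other symbols are {\it free}, and receive independent uniform vertices. We group these choices into one variable for each node and each arc of the original network. The new symbols of a piece belong to the variable of its node, or of the arc that its node subdivides. Each piece depends on at most three variables and contains symbols of at most one root. Each variable affects $O(k)$ pieces.

Call a formal edge {\it free} if it is not a root. Such an edge contains a free symbol. Let $T$ run over all free edges and all end sets. Each $T$ has at most $k-1$ root symbols. Each root occurs in $O(k^2)$ of these sets, and there are $O(k^2\Lambda|X_0|)$ of them in all. Applying Lemma \ref{weight} for each number $j$ of root symbols, we obtain
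\begin{equation}\label{total}
\sum_T\E\wt(T,e)=O(k^3\xi_1)\quad\text{for every $k$-set $e$.}
\end{equation}
There are three kinds of bad events.
\begin{enumerate}[label=(\alph*)]
\item For a given variable, two different symbols in the pieces that it affects receive the same vertex. These $O(k^2)$ symbols involve at most five variables and at most one root, so the probability is $O(k^4/n)$.
\item A given free edge is mapped into $X_0\cup X_1\cup X_2$. Exposing a free symbol last shows that the probability is $O(\xi_2)$.
\item Two given free edges, whose pieces have no variable in common, are mapped to the same $k$-set. For a fixed first edge, these probabilities sum to $O(k^3\xi_1)$ by \eqref{total}.
\end{enumerate}
Lemma \ref{lll} applies, and we condition on avoiding all bad events. The formal pieces become pieces whose edges are all distinct and avoid $X_0\cup X_2$.

Suppose that each piece $P$ determines a number $\psi_P\in[0,1]$, and let $\mu$ be the expectation of $\sum_P\psi_P$ before conditioning. Divide the pieces into $O(k)$ classes so that no two pieces in a class share a variable. Let $\mu'$ be the contribution of one class to $\mu$. Expanding the product and using Lemma \ref{lll}, we see that the conditional expectation of $\prod(1+\psi_P)$ over this class is at most $e^{8\mu'}$. Since $2^{\psi_P}\leq1+\psi_P$, Markov's inequality shows that very likely the class has sum at most $12\mu'+\Lambda$. Hence very likely
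$$\sum_P\psi_P\leq12\mu+O(k\Lambda).$$

After rescaling, we apply this to three counts. The number of free edges containing a given $(k-1)$-set has mean $O(k^3\xi_1n)$, and the total weight of the end sets at a given $k$-set has mean $O(k^3\xi_1)$, both by \eqref{total}. The number of pieces containing a given vertex has mean $O(k^2\xi_1Q)$, since the vertex lies in $O(k\xi_1Q)$ roots and there are $O(k^2\Lambda|X_0|)$ free symbols. So we may fix an outcome in which the pieces are $\Lambda^4\xi_1$-sparse and their edges have codegree at most $\Lambda^4\xi_1n$.

\medskip\noindent{\it Step 3: balancing the degrees.}
Let $\ex(v)$ be the total excess of $v$ in these pieces, so that $|\ex(v)|\leq K:=\Lambda^4\xi_1Q$. Put
$$c=\Big(1-\frac rd\Big)\frac n{n-1},\qquad n_v=\Big\lceil\frac{K-\ex(v)}c\Big\rceil=O(kK).$$
For every $v$, add $n_v$ independent uniformly random blocks with first entry $v$. Such a block gives excess $1-r/d$ to $v$, and expected excess $-(1-r/d)/(n-1)$ to each other vertex. The expected total excess of $v$ is now
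$$\ex(v)+cn_v-\frac cn\sum_{u\in V}n_u ,$$
which is independent of $v$ up to $O(1)$. By (P1), applied separately to the positive and negative excesses, very likely any two total excesses differ by $O(n^{-1/2}Q)$. The new blocks contain a given vertex $O(k^2K)$ times in expectation. By Lemma \ref{weight}(i), their end sets have expected total weight $O(k^2K/Q)$ at any $k$-set. So by (P1) we may also assume that the enlarged family is $\Lambda^7\xi_1$-sparse, and hence $\xi_2^{30a}$-sparse.

By Lemmas \ref{group} and \ref{link}, all these pieces can be placed in edge-disjoint Hamilton $\ell$-cycles whose other edges lie in $X_2$. Let $A$ be the union of these cycles. It is disjoint from $X_0$ and satisfies (A1). The last assertion of Lemma \ref{link} gives (A2).

\medskip\noindent{\it Step 4: the detachment.}
Let $X'\subseteq X_0$ and $j=|X'|$. By Lemma \ref{butterfly}, the subdivided network has disjoint paths from $X'$ to $o_1,\dots,o_j$. For every node on these paths other than the initial ones, use \eqref{move} to turn its edge into the edge of the preceding node. By Lemma \ref{switch}, each cycle of $A$ remains a Hamilton $\ell$-cycle. Along each path, the first edge becomes covered, the last edge becomes uncovered, and every other edge is still covered once. So the new cycles decompose $(A\cup X')\setminus\{o_1,\dots,o_j\}$. The edges $o_1,\dots,o_j$ form $\lfloor j/m\rfloor$ cycles and fewer than $m$ consecutive edges of another. This proves (A3).
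\end{proof}

\section{Amalgamated Blocks}\label{blocks}

Throughout this section $\eta=n^{-1/3}$, and $G$ is a $k$-graph on $V$ of density $h=|G|/\binom nk$ such that
\begin{enumerate}
\item[(G1)] the complement of $G$ has codegree at most $3\xi_2n$, and
\item[(G2)] every vertex has degree $(h+O(\eta))kQ$.
\end{enumerate}
We must cover $G$ far more accurately than (G1) suggests. The odd hinges allow us to correct this irregularity fractionally.

Let $(B,B')$ be a uniformly random pair of disjoint blocks, and let $e_1,\dots,e_a$ be the edges of its link, in order. For a real function $\omega$ of such pairs, define
$$\omega^+(B)=\E[\omega\mid B],\qquad \omega^-(B')=\E[\omega\mid B'],\qquad \omega^\circ(e)=\frac1a\sum_{i=1}^a\E[\omega\mid e_i=e].$$

\begin{lemma}\label{boost}
There is a function $\omega$ with values in $[0,2]$, vanishing unless the link is contained in $G$, such that $\omega^+$ and $\omega^-$ are everywhere $1\pm n^{-1/4}$, and $\omega^\circ(e)=1/h\pm n^{-1/4}$ for all $e\in G$.
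\end{lemma}
\begin{proof}
Let $\chi$ be the indicator that the link is contained in $G$. The {\it error} of $\omega$ is the largest absolute value taken by
$$f^+=1-\omega^+,\qquad f^-=1-\omega^-,\qquad f^\circ=\mathbf 1_G/h-\omega^\circ .$$
By (G1), the probability that $\chi=0$ is $O(\xi_2)$, even given $B$, or $B'$, or $e_i=e\in G$. So $\chi$ has error $O(\xi_2)$. Suppose that $\omega$ vanishes wherever $\chi$ does, and has error $\delta\leq1$. We show how to reduce the error.

The three functions above have the same mean $\mu$. Put $\omega_1=f^+(B)+f^-(B')-\mu$. Conditioning on one block changes the distribution of the other by $O(k^2/n)$ in total variation, so $(\omega+\omega_1)^\pm=1+O(\eta)$. Let
$$f=f^\circ-\omega_1^\circ=\mathbf 1_G/h-(\omega+\omega_1)^\circ .$$
Then $f$ has mean zero and $|f|\leq4\delta$. By a {\it vertex average} we mean an average over the $k$-sets containing a given vertex. Every vertex average of $(\omega+\omega_1)^\circ$ is an average of values of $(\omega+\omega_1)^\pm$. By (G2), all vertex averages of $f$ are therefore $O(\eta)$.

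We use two kinds of random walk, which we identify with their averaging operators. The walk $M$ on $k$-sets exchanges a random element for a random non-element. For distinct $u,v$, the walk $M_{uv}$ on $(k-1)$-subsets of $V\setminus\{u,v\}$ keeps a random $(r-1)$-subset and moves to a random superset of it. Each walk discards a given element with probability at least $1/k$ per step. Coupling the incoming vertices with independent uniform ones shows that after $\Lambda$ steps, each walk is within $O(\Lambda k^2/n)=O(\eta)$ of uniform in total variation.

Let $g=\sum_{t=0}^{\Lambda-1}M^tf$. Then $(I-M)g=f+O(\eta)$. On functions of mean zero, $M$ multiplies every vertex average by $1-n/(k(n-k))\in[0,1]$. So the vertex averages of $g$ are $O(\Lambda\eta)$. It follows that
$$\varphi_{uv}(S)=g(S+u)-g(S+v)$$
has mean $O(\Lambda\eta)$ over the $(k-1)$-subsets $S$ of $V\setminus\{u,v\}$. Thus $\psi_{uv}=\sum_{t=0}^{\Lambda-1}M_{uv}^t\varphi_{uv}$ satisfies
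$$(I-M_{uv})\psi_{uv}=\varphi_{uv}+O(\Lambda\eta),\qquad \psi_{vu}=-\psi_{uv},\qquad |\psi_{uv}|\leq8\Lambda^2\delta .$$

Given $(B,B')$, let $R$ consist of the first $r-1$ entries of $B'$, and let $u,v$ be the next two entries. Define
$$\omega_2(B,B')=a\big(\psi_{uv}(B\cup R)-\overline\psi_{uv}(R)\big),$$
where $\overline\psi_{uv}(R)$ is the average of $\psi_{uv}$ over the supersets of $R$. Exchanging $u$ and $v$ moves an odd hinge of $e_1$. It changes the sign of $\omega_2$, and fixes $B$ and $e_2,\dots,e_a$. Hence $\omega_2^+=0$, and only $e_1$ contributes to $\omega_2^\circ$. The subtracted average gives $\omega_2^-=O(\Lambda^2k^2/n)=O(\eta)$. With $u\in e$ and $v\notin e$ uniformly random,
$$\omega_2^\circ(e)=\E\big[\big((I-M_{uv})\psi_{uv}\big)(e\setminus\{u\})\big]=\big((I-M)g\big)(e)+O(\Lambda\eta)=f(e)+O(\Lambda\eta).$$

So $\omega+\omega_1+\omega_2$ has error $O(\Lambda\eta)$, and $|\omega_1+\omega_2|=O(\Lambda^2\delta)$. Replace $\omega$ by $\omega+\chi\cdot(\omega_1+\omega_2)$. The new $f^\circ$ vanishes outside $G$, and the new error is $O(\Lambda\eta+\Lambda^2\xi_2\delta)$. This is at most $\delta/2$ as long as $\delta>n^{-1/4}$. Start with $\omega=\chi$ and repeat until the error is at most $n^{-1/4}$. The total change is $O(\Lambda^2\xi_2)<1$, so the values stay in $[0,2]$.
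\end{proof}

\begin{lemma}\label{bulk}
There is a list of frames that satisfy \textup{(L1)} for $X_0$ and have total load at most $\xi_0^{21a}$ at every $k$-set, such that the edges of their pieces are distinct edges of $G$, and the remaining edges of $G$ have codegree at most $\gamma n$.
\end{lemma}
\begin{proof}
Let
$$L=\Big\lfloor\frac1\gamma\Big\rfloor,\qquad W=\Big\lfloor\frac{(1-\sqrt\gamma)n}{bL}\Big\rfloor,\qquad N=\Big\lceil\frac{2n^{1/10}|G|}{a(L-1)W^2}\Big\rceil,$$
$$\Delta=(1+n^{-1/25})n^{1/10},\qquad \lambda=\Big\lceil\Big(1+\frac\gamma2\Big)\frac W{2\Delta}\Big\rceil .$$
Take $N$ independent uniformly random orderings of $V$. Cut the beginning of each into $L$ {\it layers} of $W$ blocks, and let $U$ be the set of the remaining $(1+o(1))\sqrt\gamma\,n$ vertices. Amalgamate each block into a single vertex. For blocks $B,B'$ in consecutive layers of the same ordering, include an arc from $B$ to $B'$ independently with probability $\omega(B,B')/2$, where $\omega$ comes from Lemma \ref{boost}.

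Let $\mathcal H$ be the $(a+1)$-graph with one edge for each arc, consisting of the $a$ edges of $G$ in its link and one new vertex of its own. We claim that the following are very likely.
\begin{enumerate}[label=(\alph*)]
\item Every $e\in G$ has degree $(1\pm n^{-1/25})n^{1/10}$ in $\mathcal H$, and every pair of vertices of $\mathcal H$ lies in at most $3\Lambda$ edges.
\item Every block is incident with $(1+O(n^{-1/4}))W/2$ arcs to or from each neighboring layer.
\item For each ordering and each $(k-1)$-set $S$, at least $\xi_0|U|/2$ vertices $v\in U$ satisfy $S+v\in X_0$.
\item For every $k$-set $e$, the sum over all orderings of
$$Z(e)=\lambda\Big(|U|\,p(\varnothing,e)+\sum_Bc_B\sum_{T}p(T,e)\Big)$$
is at most $\xi_0^{21a}$. Here $T$ runs over the end sets of the block $B$, and $c_B$ is $1$ in the first and last layers and $\gamma$ elsewhere.
\end{enumerate}
For (a), one ordering puts a given $k$-set in at most one link. By Lemma \ref{boost} the expected degree is $(1+O(n^{-1/4}))n^{1/10}$, and the expected number of links containing two given $k$-sets is $O(k\Delta/n)$. So (P1) applies. For (b), fix the block, apply (P2) to the sum of its weights $\omega$, and then apply (P1) to the choice of arcs. Property (c) follows from (R1) and (P2). For (d), we have $\E p(T,e)=1/\binom nk$ and $N\lambda=O(kQ)$, so the sum has mean $O(k\sqrt\gamma)=O(k\xi_0^{25a})$. A term is nonzero only if $T=e\setminus U$, which gives $Z(e)=O(\lambda/|U|)=O(n^{-1/10})$. So (P1) applies after rescaling. Fix an outcome satisfying (a)--(d).

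Apply Theorem \ref{egj} to $\mathcal H$, noting that $\Delta^{-\varepsilon}\leq\gamma^2$. As weight functions, use the indicators of the sets of arcs in (b) and, for each $(k-1)$-set, the indicator that some edge of the link contains it. We obtain a set $\mathcal M$ of arcs with edge-disjoint links. The edges of $G$ outside these links have codegree $O(\gamma^2n)\leq\gamma n$. Between any two consecutive layers, $\mathcal M$ forms a bipartite graph whose degrees lie between $(1-\gamma)\lambda$ and $\lambda$.

In such a bipartite graph, the stars on one side together with the set of all arcs form a laminar family, and the stars on the other side form another. By Lemma \ref{nw}, the graph splits into $\lambda$ matchings, each with at least $(1-\gamma)W-1$ arcs. For each ordering and each $1\leq i\leq\lambda$, the $i$th matchings together partition the blocks into at most $3W$ directed paths. Detaching the blocks turns these paths into the pieces of a frame.

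These frames satisfy (L1) by (c), since $3W\leq\xi_0^{5a}|U|$. A block in an inner layer begins a piece in at most $\gamma\lambda$ frames, and ends one in at most $\gamma\lambda$ frames. So the total load is bounded by the sum in (d).
\end{proof}

\section{Baranyai's Theorem with Cycles}\label{lambda}

The shape of the remainder in (H2) gives a result for the $\lambda$-fold complete hypergraph. It shows that in the connected version of Baranyai's theorem \cite[Theorem 5.1]{Bah}, when all classes have $m$ edges, the classes can be taken to be cycles.

\begin{theorem}
Let $k,\ell,n,m$ be as in Theorem \ref{main}, and let $\lambda$ be any positive integer. Then $\lambda K_n^k$ decomposes into Hamilton $\ell$-cycles if and only if $m$ divides $\lambda\binom nk$.
\end{theorem}
\begin{proof}
Necessity follows by counting edges. For sufficiency, let $j$ be the remainder of $\binom nk$ modulo $m$, and fix a Hamilton $\ell$-cycle with edges indexed in order by the integers modulo $m$. Apply Theorem \ref{main} to each copy of $K_n^k$. By permuting the vertices, we may assume that the edges left over in the $i$th copy have indices $(i-1)j+1,\dots,ij$. Since $m$ divides $\lambda j$, all these edges together form $\lambda j/m$ copies of the fixed cycle.
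\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

Let $A$ be given by Lemma \ref{absorb}, and let $G=K_n^k\setminus(A\cup X_0)$. By (A1), (A2) and (R1), $G$ satisfies (G1) and (G2). Take the frames given by Lemma \ref{bulk}, and let $R$ be the set of edges of $G$ that they do not cover. The codegree of $R$ is at most $\gamma n$.

Independently for each $x\in R$, order $x$ at random and append $d-r$ random distinct vertices from outside $x$. This gives a piece of length $(a+1)d$ whose only edge is $x$. The expected number of these pieces containing a given vertex is $O(k\gamma Q)$. By Lemma \ref{weight}, their end sets have expected total weight $O(k\gamma)$ at every $k$-set. By (P1), we may assume that the pieces are $O(k\gamma)$-sparse, and hence $\xi_0^{30a}$-sparse. Partition them into frames by Lemma \ref{group}.

Every edge of $G$ now lies in exactly one piece of exactly one frame, and the pieces have no other edges. All the frames satisfy (L1) for $X_0$, and their total load is at most $2\xi_0^{21a}\leq\xi_0^{20a}$. Lemma \ref{link} completes them to edge-disjoint Hamilton $\ell$-cycles, which cover $G$ and part of $X_0$.

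The edges of $K_n^k$ that remain form $A\cup X'$ for some $X'\subseteq X_0$. By (A3), they can be partitioned into Hamilton $\ell$-cycles and a set as in (H2). Counting edges gives the number of cycles in (H1). \qed

\end{document}
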